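# $\pi_1$-null $s$-cobordisms and round handle slice links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a family of 5-dimensional $s$-cobordisms, which differ from a product only over a $\pi_1$-null submanifold, are topologically products. The ambient fundamental group is arbitrary. The same method shows that every homotopically trivial$^+$ link is round handle slice. This solves the Round Handle Problem of Freedman and Krushkal for two-component links and for boundary links.

## 1. Introduction

A 5-dimensional topological $s$-cobordism is a product when its fundamental group is good [FQ90, Theorem 7.1A], but little is known for other groups. According to a recent preprint [OAI26], which we do not use, no group containing a nonabelian free group is good, and the surgery and $s$-cobordism conjectures cannot both hold. The main tool for arbitrary groups is $\pi_1$-null surgery [FQ90, Theorem 6.1], which embeds spheres after changing the ambient manifold by an $s$-cobordism. Freedman and Teichner [FT95] and Cha, Kim and Powell [CKP20] used it to slice links. They could disregard the $s$-cobordism, because a contractible 4-manifold with boundary $S^3$ is a ball.

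We treat two problems in which the ambient manifold must be kept. The first is the $s$-cobordism problem itself, under a $\pi_1$-null hypothesis.

**Theorem A.** *Let $M$ be a compact connected oriented topological 4-manifold, and let $N\subset \operatorname{int}M$ be a compact connected $\pi_1$-null submanifold of codimension zero. Let $(Z_0;N,N')$ be a compact oriented cobordism rel boundary such that*

1. $H_*(Z_0,N;\mathbb Z)=0$,
2. *$\pi_1(N)\to\pi_1(Z_0)$ is surjective, and*
3. *$\pi_1(N')\to\pi_1(Z_0)$ is an isomorphism.*

*Then $Z=\big((M\smallsetminus\operatorname{int}N)\times I\big)\cup Z_0$ is a product. In particular $(M\smallsetminus\operatorname{int}N)\cup N'$ is homeomorphic to $M$ rel boundary.*

Here a subset is *$\pi_1$-null* if each of its loops is null-homotopic in the ambient manifold. A *product* is a cobordism homeomorphic to $M\times I$ rel $M\times0\cup\partial M\times I$. Only integral homology appears in the hypotheses, and $Z_0$ need not be an $h$-cobordism. In Section 7.1 we apply the theorem to knot surgery along $\pi_1$-null tori.

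The second problem is due to Freedman and Krushkal [FK16, Section 5.1]; we follow the formulation in [KPT21]. Let $L\subset S^3$ be a link with vanishing linking numbers. Let $\lambda_i$ be a zero-framed longitude of $L_i$, and let $\mu_i$ be a meridian small enough not to link $\lambda_i$.

**Definition 1.1.** The manifold $R(L)$ is obtained from $D^4$ by attaching, for each $i$, a round handle $S^1\times D^2\times D^1$ along $\mu_i\sqcup\lambda_i$ with the zero framings. The link $L$ is *round handle slice* if $L\subset\partial R(L)$ bounds disjoint locally flat discs in $R(L)$.

The *Round Handle Problem* asks whether every such link is round handle slice. The answer is known to be yes for knots [KPT21]. Following [FT95], call $L$ *homotopically trivial$^+$* if $L\cup\lambda_i$ is link homotopically trivial for every $i$.

**Theorem B.** *Every homotopically trivial$^+$ link is round handle slice. In particular this holds for every two-component link with linking number zero, and for every boundary link.*

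The two special cases are homotopically trivial$^+$ by [FT95, Lemma 2.7]; see [CKP20, Section 6].

Both proofs start from the central idea of [FT95] and [CKP20]: Milnor's relations can be realised by finger moves that preserve $\pi_1$-nullity. We apply this in the universal cover. Each lift of a $\pi_1$-null configuration then contributes an abelian normal subgroup to the fundamental group of the complement, and finitely many lifts generate a nilpotent group. This lets us equip Whitney discs with a $\pi_1$-null system of capped dual tori, without changing the ambient manifold.

We do not settle the Round Handle Problem for all links, nor the general $s$-cobordism conjecture. Section 7 reviews earlier work and Section 8 lists what remains.

**Conventions.** Manifolds are oriented and immersed surfaces are generic. We use twisting, Whitney moves, finger moves, tubing, contraction and pushing down as in [FQ90, Chapters 1 and 2]. After deleting the boundary and a point, a topological 4-manifold can be smoothed so that a given finite transverse collection of closed locally flat surfaces is smooth [FQ90, Sections 8.2 and 9.3]. We do this without comment.

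## 2. Finger moves and nilpotent groups

Let $X$ be a connected 4-manifold with universal cover $\widetilde X$. A compact polyhedron or an open set in $X$ is $\pi_1$-null exactly when $\widetilde X\to X$ has a section over it. A section over a compact set extends to a neighbourhood. Hence small perturbations, parallel copies and interior twists preserve $\pi_1$-nullity.

### 2.1. Finger moves and dual spheres

Let $F\subset X$ be a union of immersed surfaces, or of capped surfaces. Suppose that $F$ and the basepoint lie in a connected $\pi_1$-null open set $O$. Put
$$G=\pi_1(X\smallsetminus F),\qquad K=\ker\big(G\to\pi_1(X)\big).$$
An *$O$-meridian* is a meridian of one of the surfaces or caps, joined to the basepoint by a path in $O\smallsetminus F$.

**Lemma 2.1.** *Let $a,b$ be $O$-meridians and let $k\in K$. There is a finger move between the corresponding surfaces whose effect on $G$ is to add the relation $[a,kbk^{-1}]=1$. After any finite number of such moves, $F$ is still $\pi_1$-null.*

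*Proof.* The basing paths of $a$ and $kbk^{-1}$ together form an arc from one surface to the other. The finger move along this arc adds the stated relation [Cas86, Lecture I]. Since $k\in K$, the arc is homotopic in $X$, rel endpoints, to an arc in $O$. So a section over $O$, restricted to $F$, extends over the arc. The same holds for finitely many disjoint arcs, and the moves take place near the union of $F$ with these arcs. ∎

A *geometric dual* for one of the surfaces $F_j$ in $F$ is an immersed sphere meeting $F$ in a single transverse point, which lies in $F_j$. One exists if the meridian of $F_j$ is trivial in $G$. We call $F$ *$\pi_1$-negligible* if $K=1$.

**Lemma 2.2.** *Suppose that $F_1,\dots,F_n$ have geometric duals. Let $t$ be an immersed sphere meeting $F$ only in these surfaces, with $t\cdot F_j=\delta_{1j}$ and $t\cdot t=0$ in $\mathbb Z$. Then $F_1$ has a geometric dual with even normal Euler number.*

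*Proof.* Tube all but one of the intersections of $t$ with $F$ into copies of the given duals. The copies cancel in pairs, so the homology class of $t$ is unchanged. The normal Euler number is congruent to $t\cdot t$ modulo 2. ∎

### 2.2. Products of abelian normal subgroups

We write $\Gamma_\omega$ for the intersection of the lower central series of a group $\Gamma$.

**Lemma 2.3.**

1. *A product of finitely many abelian normal subgroups of a group is nilpotent.*
2. *Let $K$ be normal in a group $G$, and let $P$ be an abelian normal subgroup of $K$. Let $H$ be a finitely generated subgroup of the normal closure of $P$ in $G$. If $P$ lies in the normal closure in $K$ of $[P,H]$, then $P=1$.*

*Proof.* Part (1) is a case of Fitting's theorem. For subgroups $Q_1,\dots,Q_n$, each $(n+1)$-fold commutator $[Q_{i_0},\dots,Q_{i_n}]$ has a repeated index $i$, and so lies in $[Q_i,Q_i]=1$.

For (2), every $G$-conjugate of $P$ is an abelian normal subgroup of $K$. Choose finitely many of them, including $P$, whose product $Q$ contains $H$. Then $Q$ is nilpotent and normal in $K$, and $P\subset[P,Q]$. Iterating this inclusion gives $P=1$. ∎

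## 3. Null-homotopies that are $\pi_1$-null

The goal of this section is the following proposition. The use of the Milnor group [Mil54] to separate discs follows [FT95] and [CKP20, Lemma 3.3]; compare [CFT09]. The additional point is that we separate a null-homotopy from sheets of itself.

**Proposition 3.1.** *Let $X$ be a connected smooth 4-manifold, and let $Y\subset\partial X$ be a compact connected 3-manifold that is $\pi_1$-null in $X$. Let $W$ be a compact properly immersed surface with $\partial W\cap Y=\emptyset$. Let $a_1,\dots,a_r\subset\operatorname{int}Y$ be disjoint circles representing elements of $\pi_1(Y)_\omega$. After finger moves on $W$, the $a_j$ bound properly immersed discs $D_j$ such that*

1. *$D_j\cap W=\emptyset$,*
2. *$Y\cup\bigcup_jD_j$ is $\pi_1$-null, and*
3. *$D_j$ is homologous rel boundary to a 2-chain in $Y$.*

*Proof.* Choose a collar $\partial X\times[0,1]$ in which $W$ is a product. Take finitely many disjoint circles in $\operatorname{int}Y\times1$ that normally generate $\pi_1(Y)$. They bound immersed discs outside the collar, transverse to $W$. Add a local self-intersection to each disc, and call their union $E$. Thickening $E$ gives a simply connected manifold
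$$U=(Y\times[0,1])\cup(\text{2-handles})$$
and an immersion $\varphi\colon U\to X$.

Write each handle as $D^2\times D^2$, with core $D^2\times0$. For each double point $q$ of $E$, the map $\varphi$ identifies two blocks $Q_q=\delta_q\times D^2$ and $Q'_q=\delta'_q\times D^2$ by exchanging the factors. We choose arbitrarily which block is which. There are no other identifications, so $\varphi$ is injective on $U\smallsetminus\bigcup Q'_q$.

Let $S_q$ be the central fibre of $Q_q$, parametrised as a map $S_q\colon\delta'_q\to U$ with $\varphi S_q(x)=\varphi(x,0)$. For each point $q\in W\cap E$, let $S_q$ be the fibre over $q$. We may assume that $W\cap\varphi(U)$ is the union of the images of these last fibres. The $S_q$ of both types form a collection $S$ of disjoint properly embedded discs in $U$, with at least one in every handle.

Since $U$ is simply connected, $\pi_1(U\smallsetminus S)$ is normally generated by meridians $y_q$, one for each disc. Its quotient by all the relations $[y_q,wy_qw^{-1}]=1$ is nilpotent, by Lemma 2.3(1). The circles $a_j\subset Y\times0$ therefore die in this quotient, and finitely many of the relations suffice to kill them.

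Realise these relations by finger moves of each $S_q$ with itself. We obtain disjoint immersed discs $S'_q$, with union $S'$. By general position the guiding arcs miss the central fibres of the blocks $Q'_q$. So we may arrange that $S'$ misses a slight enlargement of each such block. Now $a_j$ bounds a map $d_j\colon D^2\to U\smallsetminus S'$, taking the interior into $\operatorname{int}U$. Shrink the fibres in the enlarged blocks, so that the image of each $d_j$ meets $Q'_q$ only in $\delta'_q\times0$.

Let $C$ be the union of $Y\times0$ and the images of the $d_j$. Define $\Phi\colon C\to X$ by
$$
\Phi(v)=\begin{cases}\varphi(v)&\text{if } v\notin\bigcup Q'_q,\\ \varphi S'_q(x)&\text{if } v=(x,0)\in\delta'_q\times0.\end{cases}
$$
This is continuous, because $S'_q=S_q$ on $\partial\delta'_q$. Put $D_j=\Phi\circ d_j$. In $W$, replace $\varphi(S_q)$ by $\varphi(S'_q)$ for each $q\in W\cap E$. This changes $W$ by finger moves.

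The discs $S'_q$ are disjoint from one another and from $C$, and they lie where $\varphi$ is injective. It follows that $\Phi(C)$ misses the new $W$, which is (1). It also follows that

$(*)$ distinct points of $C$ with the same image under $\Phi$ lie in a single disc $\delta'_q\times0$, and have the same image under $S'_q$.

Lift $\varphi$ to $\widetilde\varphi\colon U\to\widetilde X$. For each double point $q$ of $E$, there is a deck transformation $g_q$ with $g_q\widetilde\varphi S_q(x)=\widetilde\varphi(x,0)$. Define a lift $\widetilde\Phi$ of $\Phi$ to be $\widetilde\varphi$ in the first case above and $g_q\widetilde\varphi S'_q$ in the second. By $(*)$, the map $\widetilde\Phi$ factors through $\Phi(C)$. Since $C$ is compact, we obtain a continuous section over $\Phi(C)$. This proves (2).

The group $H_2(U,Y\times0)$ is free on the cores of the handles, and the coefficients of a class are its intersection numbers with the $S_q$. These vanish for $d_j$, which misses $S'$. Undoing the finger moves gives a homotopy rel boundary from $D_j$ to $\varphi\circ d_j$, so (3) holds. Finally, a small perturbation makes the $D_j$ generic immersions and preserves all three properties. ∎

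## 4. Flat discs from capped dual tori

Let $W=\{W_i\}$ be framed, properly immersed discs in a connected smooth 4-manifold $X$, with disjointly embedded boundaries.

**Definition 4.1.** A *system of capped dual tori* for $W$ is a collection $T^c=\{T_i^c\}$ of capped tori with the following properties.

- The bodies $T_i$ are framed and disjointly embedded.
- The body $T_i$ meets $W$ in a single transverse point, which lies in $W_i$.
- The caps are framed, they miss $W$, and their interiors miss the bodies.

Caps may intersect themselves and one another.

**Proposition 4.2.** *If $W$ has a system of capped dual tori whose union is $\pi_1$-null, then there are disjoint locally flat discs in $X$ with the same framed boundary as $W$.*

No assumption is made on the double point loops of $W$. This mechanism underlies [FQ90, Chapter 6], where it is used after stabilising the manifold; see [Kru02, Section 1]. Our handling of the dual tori is close to [PRT25]. We include a proof of the form we need, based on the following consequence of Freedman's work.

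**Theorem 4.3** ([CP16, Theorem 3.4], for the trivial group). *Let $\mathcal G$ be a properly immersed union of disc-like capped gropes of height two in $X$; thus the bodies are disjointly embedded and caps meet only caps. Let $\Sigma$ be the first stage and $\nu\mathcal G$ a thickening. If $\pi_1(\nu\mathcal G\smallsetminus\Sigma)\to\pi_1(X\smallsetminus\Sigma)$ is trivial for every basepoint, then there are disjoint locally flat discs in $X$ with the same framed boundary as $\mathcal G$.*

The hypothesis involves finitely many null-homotopies, so compactness of $X$ is immaterial.

**Lemma 4.4.** *For every $n$, any neighbourhood of $T^c$ contains a new system of capped dual tori and framed immersed spheres $R_i^1,\dots,R_i^n$, such that $R_i^k$ meets $W$ in a single point, lying in $W_i$. The spheres are pairwise disjoint and miss the new capped tori.*

*Proof.* Take $n+1$ parallel copies of $T^c$. They intersect only in their caps. Contract the capped tori of the first $n$ copies, one torus at a time. After each contraction, push all remaining caps off the resulting sphere [FQ90, Section 2.3]. This creates intersections only among the remaining caps. It affects neither $W$ nor the spheres already constructed. ∎

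*Proof of Proposition 4.2.* Apply Lemma 4.4 in a $\pi_1$-null neighbourhood of $T^c$, and continue to write $T^c$ for the new system. At each double point of $W$, tube one sheet along an arc in the other sheet into one of the spheres. Use a different sphere for each double point, and discard the unused spheres. We obtain disjoint framed discs $W_i'$, for which $T^c$ is a system of capped dual tori.

The double point loops of $W_i'$ are conjugate to those of the spheres, so $W_i'$ is $\pi_1$-null. The $W_i'$ are disjoint and each meets $T^c$ in one point. Hence $W'\cup T^c$ is $\pi_1$-null, by the Seifert–van Kampen theorem. The remaining constructions take place in a $\pi_1$-null neighbourhood $O$ of this union.

Apply Lemma 4.4 again, to obtain spheres $R_i$ dual to $W'$ and disjoint from the capped tori. Take two parallel copies $T'$ and $T''$ of the capped tori. Remove the double points of $W'$ by tubing into parallel copies of $T'$. This gives capped surfaces whose bodies $\Sigma_i$ are disjointly embedded and miss the interiors of the caps.

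The caps of $T''$ may meet the caps of $\Sigma$. At each such point, push the cap of $T''$ down to $\Sigma$, and tube the two resulting intersections into parallel copies of $R_i$. The tubes follow arcs in $\Sigma$ that avoid the attaching circles of its caps. This is possible because these circles do not separate $\Sigma_i$. Now $T''$ meets the capped surfaces only in its dual points on $\Sigma$.

Next, push each intersection among the caps of $\Sigma$ down to $\Sigma$, and tube the two resulting points into parallel copies of $T''$. The caps of $\Sigma$ become disjointly embedded surfaces. Their own caps are parallel to those of $T''$, and so miss all the bodies. Add trivial capped handles to any stage of genus zero. We have obtained a properly immersed union $\mathcal G\subset O$ of capped gropes of height two, with the framed boundary of $W$.

The spheres $R_i$ are geometrically dual to $\Sigma$, so $\pi_1(X\smallsetminus\Sigma)\to\pi_1(X)$ is an isomorphism. Since $O$ is $\pi_1$-null, Theorem 4.3 applies. ∎

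## 5. Cancelling the handles

The main step towards Theorem A is the following Whitney trick.

**Proposition 5.1.** *Let $A=\bigsqcup A_i$ and $B=\bigsqcup B_i$ be transverse families of locally flat spheres with trivial normal bundles in a connected 4-manifold $V$. Suppose that each family is disjointly embedded and that $A_i\cdot B_j=\delta_{ij}\in\mathbb Z$. If $A\cup B$ is connected, $\pi_1$-null and $\pi_1$-negligible, then $B$ can be isotoped so that $|A_i\cap B_j|=\delta_{ij}$.*

We first deduce the theorem from it.

*Proof of Theorem A, assuming Proposition 5.1.* The cobordism $Z_0$ has a handle decomposition relative to $N$ [FQ90, Theorem 9.1]. By (2) and (3), both $(Z_0,N)$ and $(Z_0,N')$ are 1-connected. So handle trading [Wal71] leaves only 2- and 3-handles.

Let $V_0\subset V$ be the middle levels of $Z_0\subset Z$. Let $A\subset V_0$ be the belt spheres of the 2-handles, and let $B\subset V_0$ be the attaching spheres of the 3-handles. By (1), after handle slides we have $A_i\cdot B_j=\delta_{ij}$. Make $F=A\cup B$ connected by finger moves between $A$ and $B$ in $V_0$. We record three facts.

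(a) *$V_0$ is $\pi_1$-null in $V$.* Indeed $\pi_1(V_0)\cong\pi_1(Z_0)$ and $\pi_1(V)\cong\pi_1(Z)$. The map $\pi_1(Z_0)\to\pi_1(Z)$ is trivial by (2), since $N$ is $\pi_1$-null.

(b) *$A$ is $\pi_1$-negligible in $V$.* The complement $V\smallsetminus A$ is the complement in $M$ of the attaching circles. The meridians of $A$ are parallel to these circles, which lie in $N$ and so are null-homotopic.

(c) *$B$ is $\pi_1$-negligible in $V_0$.* The complement $V_0\smallsetminus B$ is the complement in $N'$ of the belt circles of the 3-handles. These circles are null-homotopic in $Z_0$, and hence in $N'$ by (3).

**Claim 1.** *After finger moves between $A$ and $B$, the union $F$ is $\pi_1$-null and $\pi_1$-negligible in $V$.*

*Proof.* Use the notation of Section 2.1, with ambient manifold $V$ and $O=\operatorname{int}V_0$. Let $H\subset K$ be the image of $\pi_1(O\smallsetminus F)$, which is finitely generated. Let $P_A$ and $P_B$ be the normal closures in $K$ of the $O$-meridians of $A$ and of $B$.

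By (c), a meridian of $B$ lies in the normal closure of the meridians of $A$ in $\pi_1(O\smallsetminus F)$. Thus $P_B\subset P_A$. By (b), the normal closure of $P_B$ in $G$ is $K$.

Let $\overline G$ be the quotient of $G$ by all relations $[a,kbk^{-1}]=1$, where $a$ and $b$ are $O$-meridians of $A$ and $B$ respectively, and $k\in K$. The images $\overline P_A$ and $\overline P_B$ commute, so $\overline P_B$ is abelian.

A parallel copy of $A_j$ lies in $O$ and misses $A$. Puncturing it at its intersections with $B$ gives a relation among $O$-meridians of $B$. Any two $O$-meridians of the same sphere, with the same orientation, are conjugate by an element of $H$. Since $A_j\cdot B_l=\delta_{jl}$, this relation shows that the meridian of $B_j$ lies in the normal closure in $\overline K$ of $[\overline P_B,\overline H]$.

Lemma 2.3(2) now gives $\overline P_B=1$, and so $\overline K=1$. As $K$ is normally generated by finitely many meridians, finitely many of the relations kill $K$. Realise them using Lemma 2.1. ∎

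Finger moves between $A$ and $B$ are isotopies of $B$. Hence Proposition 5.1 applies, and makes $B$ geometrically dual to $A$. All the handles of $Z$ then cancel, so $Z$ is a product. ∎

*Proof of Proposition 5.1.* Put $F=A\cup B$. Keep one positive point of each $A_i\cap B_i$, and pair the other intersection points, with opposite signs, by disjoint Whitney circles. Since $F$ is $\pi_1$-null and $\pi_1$-negligible, these circles bound immersed Whitney discs $W_p$ whose interiors miss $F$.

We may assume that the $W_p$ are framed. To see this, apply Lemma 2.2 to a parallel copy of $B_i$, to obtain a geometric dual for $A_i$ with even Euler number. A boundary twist about $A_i$, followed by tubing into this dual, changes the parity of the framing obstruction. Interior twists remove an even obstruction.

Let $\nu$ be a thin regular neighbourhood of $F$, and let $X=V\smallsetminus\operatorname{int}\nu$. Then $\pi_1(X)\cong\pi_1(V)$, so $\partial\nu$ is $\pi_1$-null in $X$. Regard the $W_p$ as properly immersed in $X$, with boundary a link $\gamma\subset\partial\nu$. Let $T_p\subset\partial\nu$ be the Clifford torus at one of the two points paired by $W_p$. It meets $\gamma$ in a single point, which lies in $\partial W_p$. Let $Y$ be the exterior of $\gamma$ in $\partial\nu$.

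**Claim 2.** *Every meridian of $F$ in $Y$ lies in $\pi_1(Y)_\omega$.*

*Proof.* The intersection form of $\nu$ is unimodular, so $H_1(\partial\nu)\to H_1(\nu)$ is an isomorphism. The meridians of $\gamma$ bound the punctured tori $T_p\cap Y$, so $H_1(Y)\to H_1(\partial\nu)$ is an isomorphism too. The group $\pi_1(\nu)$ is free and so has trivial second homology. By Stallings' theorem [Sta65], the map $\pi_1(Y)\to\pi_1(\nu)$ induces isomorphisms on all lower central quotients. The meridians of $F$ lie in its kernel. ∎

**Claim 3.** *After finger moves on $W$, there is a $\pi_1$-null system of capped dual tori for $W$ in $X$.*

*Proof.* Choose a collar $\partial\nu\times[0,2]\subset X$ in which $W$ is a product. The bodies will be the tori $T_p\times1$.

A meridian of $A$ and a meridian of $B$ form a symplectic basis on $T_p$, which we choose to miss $\gamma$. Push these two curves off $T_p$ to opposite sides in $\partial\nu$. Over all $p$, this gives disjoint circles $a_j\subset Y$. Join each basis curve on $T_p\times1$ to $a_j\times2$, using the trace of the push followed by $a_j\times[1,2]$.

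By Claim 2, Proposition 3.1 applies to $Y\times2$ in $X\smallsetminus(\partial\nu\times[0,2))$. The resulting discs $D_j$ complete our annuli to caps. These caps miss $W$, and their interiors miss the bodies. The section over $(Y\times2)\cup\bigcup D_j$ extends over the collar, because $Y$ is connected and the collar is $\pi_1$-null. So the union of the capped tori is $\pi_1$-null.

It remains to frame the caps. Each basis curve bounds a meridional disc of $F$, and the framing induced by the Clifford torus extends over that disc. By Proposition 3.1(3), the union of this disc with our cap is homologous to a class in $H_2(\nu)$. The intersection form of $\nu$ is even. So the framing obstruction of the cap is even, and interior twists remove it. ∎

Proposition 4.2 now gives disjoint, framed, locally flat Whitney discs whose interiors miss $F$. The Whitney moves along them give the required isotopy of $B$. ∎

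## 6. Slicing links in $R(L)$

We now prove Theorem B. Let $L$ be homotopically trivial$^+$. By [FT95, Lemma 3.2], or [CKP20, Lemma 3.3], there are immersed discs $\Delta_i$ and $\Delta_i^+$ in $D^4$ with
$$
\partial\Delta_i=L_i,\qquad\partial\Delta_i^+=\lambda_i,\qquad
\Delta_i\cap\Delta_j=\emptyset\ \ (i\ne j),\qquad\Delta_i\cap\Delta_j^+=\emptyset\ \ (\text{all }i,j).
$$
Use interior twists to make the signed count of self-intersections of each disc zero.

The circle $\mu_i$ bounds a small disc in $D^4$ that meets $\Delta_i$ once and misses the other discs. Let $B_i\subset R(L)$ be the sphere formed by this small disc, the core annulus of the round handle, and $\Delta_i^+$. The $B_i$ are geometrically dual to $\Delta=\bigsqcup\Delta_i$. They are framed and satisfy $B_i\cdot B_j=0$ for all $i,j$, because all framings and linking numbers vanish.

**Claim 4.** *The union $\Delta\cup\bigcup B_i$ is $\pi_1$-null in $R(L)$.*

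*Proof.* Start with $\bigcup\Delta_i^+$, which lies in $D^4$. Attaching a disc along each $\lambda_i$ gives $\bigcup B_i$, and adds no generators to the fundamental group. Each $\Delta_i$ is then attached at a single point, and it lies in $D^4$ too. ∎

Let $X$ be the exterior of $\Delta$ in $R(L)$. The dual spheres show that $\pi_1(X)\cong\pi_1(R(L))$. Pair the double points of each $\Delta_i$ by Whitney circles. These bound immersed Whitney discs in $D^4$. After boundary twisting and tubing into the $B_i$, we obtain framed Whitney discs $W_p$, which we regard as properly immersed in $X$.

Let $T_p$ be a Clifford torus dual to $W_p$, placed in a collar of $\partial X$, and let $T=\bigsqcup T_p$. Cap its two basis curves by meridional discs of $\Delta$, tubed along disjoint arcs in $\Delta$ into parallel copies of the $B_i$. The caps are framed, and their interiors miss $T$. They intersect only where copies of the $B_i$ do, which is outside the collar. By Claim 4, the resulting union $T^c$ lies in a connected $\pi_1$-null open subset $O$ of $X$.

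The caps may still meet $W$. The spheres $B_i$ need not have duals disjoint from $\partial R(L)$, so we remove these intersections using the capped tori themselves.

**Claim 5.** *After finger moves among the caps, $T^c$ is still $\pi_1$-null and every cap has a geometric dual with even normal Euler number.*

*Proof.* Use the notation of Section 2.1 with $F=T^c$. Let $P$ be the normal closure in $K$ of the $O$-meridians of the caps. The normal closure of $P$ in $G$ is the kernel of $G\to\pi_1(X\smallsetminus T)$. Let $\overline G$ be the quotient of $G$ by all relations $[a,kbk^{-1}]=1$, where $a,b$ are $O$-meridians of caps and $k\in K$. Then $\overline P$ is abelian.

Let $c$ be a cap, and let $c'$ be the other cap of the same torus. Take the normal circle bundle of $T$ over a parallel of $\partial c'$, and surger it along two parallel copies of $c'$. This gives the transverse sphere $t_c\subset O\smallsetminus T$ of [FQ90, Section 2.6]. It is null-homologous in $X$. It meets $c$ once near $\partial c$, and its other intersections with caps come from the two copies of $c'$.

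Since $B_i\cdot B_j=0$, the intersections of each copy of $c'$ with each cap can be paired with opposite signs. Join the points of each pair by an arc in that copy and an arc in the cap, both outside the collar. Push the resulting loop off $T^c$, and call it $z$. It lies in $O$ and so is null-homotopic in $X$. It is then null-homotopic in the complement of the collar, which misses $T$. Hence $z$ lies in the normal closure of $P$ in $G$.

Base each $z$ along the punctured sphere $t_c$, using a basing path for $t_c$ in $O$. Let $H$ be generated by these finitely many elements, over all caps $c$. In the abelian group $\overline P$, the two punctures of a pair contribute $m\cdot zm^{-1}z^{-1}$, for a meridian $m$ of a cap. The punctured sphere $t_c$ therefore shows that a meridian of $c$ lies in $[\overline P,\overline H]$. These meridians normally generate $\overline P$ in $\overline K$, so $\overline P=1$ by Lemma 2.3(2).

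Finitely many of the relations kill the meridians of all the caps. Realise them by Lemma 2.1, along arcs that miss the spheres $t_c$. Every cap now has a geometric dual, and Lemma 2.2 applied to $t_c$ gives one with even Euler number. ∎

Tube each intersection of $W$ with a cap into a copy of one of these duals, and restore the framing by interior twists. This creates no intersections with $T^c$. Now $T^c$ is a $\pi_1$-null system of capped dual tori for $W$.

By Proposition 4.2, the Whitney circles bound disjoint, framed, locally flat Whitney discs with interiors in the complement of $\Delta$. The Whitney moves turn $\Delta$ into disjoint locally flat discs in $R(L)$ bounded by $L$. This proves Theorem B. ∎

## 7. Comparison with previously known results

The closest earlier results known to us are the following.

1. Freedman and Quinn [FQ90, Theorem 7.1A] proved the $s$-cobordism theorem for good groups. This gives Theorem A when $\pi_1(M)$ is good, or when $N$ lies in a simply connected submanifold.
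2. Quinn [Qui04] showed that every $s$-cobordism is a product outside a core with the homotopy type of a graph. His core carries the whole fundamental group. Theorem A concerns the opposite extreme.
3. Freedman and Teichner [FT95] showed that Whitehead doubles of homotopically trivial$^+$ links are freely slice. Cha, Kim and Powell [CKP20] extended this to a larger family of good boundary links. Both arguments embed spheres only up to $s$-cobordism.
4. Freedman and Krushkal [FK16], and Kim, Powell and Teichner [KPT21], showed that the surgery and $s$-cobordism conjectures for free groups together imply a positive answer to the Round Handle Problem. The latter authors deduced the case of knots unconditionally.
5. Lidman, Miller and Ray [LMR25] found knots that are not smoothly round handle slice. So the discs in Theorem B cannot be made smooth in general.

The argument of [KPT21] uses the $s$-cobordism conjecture to recognise $R(L)$, whose fundamental group is nonabelian free when $L$ has at least two components. Thus (3) and (4) do not combine to give Theorem B. For example, we know of no earlier proof that the Whitehead link is round handle slice. Theorem B reaches the same class of links as the Freedman–Teichner theorem on Whitehead doubles.

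### 7.1. Examples from knot surgery

Let $T\subset\operatorname{int}M$ be a locally flat torus with a product neighbourhood $\nu T$. Let $J$ be a knot with exterior $E_J$. Knot surgery [FS98] forms a manifold $M_J$ by replacing $\nu T$ with $S^1\times E_J$, matching the longitude of $J$ with the meridian of $T$. The homeomorphism type of $M_J$ is usually determined by assuming that the fundamental group is good, or that $T$ lies in a suitable simply connected submanifold. We need neither assumption.

**Corollary 7.1.** *Let $M$ be compact, connected and oriented, and suppose that $\partial\nu T$ is $\pi_1$-null in $M\smallsetminus\operatorname{int}\nu T$. If $J$ has Arf invariant zero, then $M_J$ is homeomorphic to $M$ rel boundary.*

*Proof.* Put $N=S^1\times E_J\subset M_J$. The group $\pi_1(N)$ is normally generated by the image of $\pi_1(\partial N)$, so $N$ is $\pi_1$-null. Identify $N'=\nu T$ with $S^1\times E_U$, where $U$ is the unknot, compatibly with the gluing.

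The zero surgery on $J$ represents the Arf invariant in $\Omega_3^{\mathrm{Spin}}(S^1)\cong\mathbb Z/2$. So it bounds a spin 4-manifold $P$ over $S^1$. After surgery on circles, $\pi_1(P)\cong\mathbb Z$ is generated by a meridian of $J$. By duality, $H_3(P)=0$ and $H_2(P)$ is free with unimodular intersection form. Every class in $H_2(P)$ is spherical, since $H_2(\mathbb Z)=0$.

View $P$ as a cobordism rel boundary from $E_J$ to $E_U$. Then $S^1\times P$ is a cobordism from $N$ to $N'$, with
$$H_2(S^1\times P)\cong H_2(T^2)\oplus H_2(P),\qquad H_3(S^1\times P)\cong H_2(P).$$
Represent a basis of the summand $H_2(P)$ by disjoint embedded 2-spheres in this 5-manifold. Their normal bundles are trivial, because it is spin. Let $Z_0$ be the result of surgery on them.

Surgery on 2-spheres in dimension five preserves $\pi_1$. By unimodularity, the spheres are dual to a basis of $H_3(S^1\times P)$. So the surgeries kill this group and the summand $H_2(P)$, and create no new homology. Thus $\pi_1(Z_0)\cong\mathbb Z^2$, and both ends include into $Z_0$ by homology equivalences. Conditions (1)–(3) of Theorem A hold, with $M_J$ as the ambient manifold. ∎

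## 8. Questions

1. Suppose that the cobordism $Z$ in Theorem A is assumed to be an $h$-cobordism. Can the isomorphism in (3) be weakened to a surjection?
2. Which links that are not homotopically trivial$^+$ are round handle slice?
3. Does Corollary 7.1 hold for knots with Arf invariant one?

For the first question, injectivity in (3) was used only to obtain the inclusion $P_B\subset P_A$ in Claim 1. Without it, finger moves between $A$ and $B$ need not make either subgroup abelian. For the second, Claim 4 requires the discs $\Delta_i$ to miss one another and all the $\Delta_j^+$. Our method therefore says nothing about the Borromean rings.
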